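\documentclass{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Zb}{\langle Z\rangle}
\newcommand{\hx}{\widehat{\xi}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Divergence and exponential accuracy of the Chapman--Enskog expansion for a mixture of monatomic and polyatomic species}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
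The Chapman--Enskog method assumes that a solution of the Boltzmann equation is a functional of its own hydrodynamic fields, and expands this functional in gradients. The Fredholm property of the linearized collision operator shows that the terms of the expansion can be computed. We study the whole series and the assumption behind it, for the nonlinear equation with hard sphere like collisions between monatomic and polyatomic species. For analytic fields the term of order $n$ is bounded by $C^{n}n!$. This rate is attained: for hard spheres the series for the stress tensor diverges factorially for almost every linear velocity field, and the same holds for almost every composition of a mixture with at least one monatomic species. The series nevertheless describes solutions beyond all orders. Consider any solution that lies below a fixed, polynomially decaying function of the molecular energy. If its hydrodynamic fields vary by at most $\ell^{-7}$ over $C\ell^{3}$ mean free paths and times, then it agrees, up to an error $e^{-c\ell}$, with a Chapman--Enskog sum of order proportional to $\ell$, evaluated on an exponentially close analytic approximation of those fields. No smoothness, preparation of the data, or closeness of the solution to a Maxwellian is assumed.
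\end{abstract}

\section{Introduction\label{S1}}

The equations of gas dynamics, together with their transport coefficients, are obtained from the Boltzmann equation by the methods of Hilbert and of Chapman and Enskog \cite{Hi,CC}. One postulates that the solution is \emph{normal}, that is, determined at each time by the densities, the flow velocity, and the temperature at that time. This dependence is then expanded in spatial gradients, and the first three orders give the Euler, Navier--Stokes, and Burnett equations. Every order requires an inversion of the linearized collision operator. For mixtures of monatomic and polyatomic species the Navier--Stokes order was computed in \cite{BBBD}, and the Fredholm property used there was proved by Bernhoff \cite{Be}. Two older questions are left, even for a single species of hard spheres. Does the series converge? In what sense is a given solution normal? For their history, see \cite{Gr,TM,GK,SR}.

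For the linearized equation the expansion is asymptotic \cite{Gr,EP}, and for hard spheres it converges on small wave numbers \cite{McL}. The dependence of linear gradient expansions on the Fourier support of the data is discussed in \cite{HSSSW}. Nonlinear examples are known where the moment equations close: for Maxwell molecules \cite{TM}, and for the BGK model, whose expansion was shown to diverge in uniform shear flow by Santos, Brey, and Dufty \cite{SBD}. For the nonlinear Boltzmann equation, fluid approximations of a fixed finite order have been justified for solutions constructed near an equilibrium, a smooth flow, or a given wave pattern, see, e.g., \cite{Ni,KMN,Ca,Guo,GJJ,CKK}. The Cauchy problem for mixtures of monatomic and polyatomic species is treated in \cite{ACG,AL,LN}. We know of no earlier bound on the growth of the nonlinear expansion for hard spheres, from above or from below, and of no result that goes beyond all orders.

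We answer both questions for the hard sphere like model of \cite{Be}, which contains the classical hard sphere gas. The terms of the series grow at most like $n!$. They do grow at this rate, already for constant densities and temperature and a linear velocity field, where the linearized expansion has only finitely many terms. On the other hand, every solution with a pointwise upper bound is normal, up to an exponentially small error, wherever its hydrodynamic fields vary slowly. This last result is local in space and time, and it does not depend on how the solution was produced. In terms of the Knudsen number $\eps$, a uniform H\"older bound on the fields gives an error $\exp(-c\eps^{-\beta})$ with $\beta>0$, and uniform analyticity in space and time gives $\exp(-c/\eps)$.

The pointwise bound is a hypothesis. It holds in the usual perturbative settings, but is not known for general data; in one space dimension Zhu \cite{Zhu} has proved a bound that grows with time. Our proof of divergence needs a monatomic species, and the purely polyatomic case of that statement remains open.

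Several known ideas enter the proofs. The upper bound uses an iteration on shrinking domains, as in Neishtadt's averaging theorem \cite{Ne}. The lower bound comes from a linearization around Nikol'skii's expanding Maxwellian \cite{Nik}, where all coefficients can be computed, and from the potential theoretic dichotomy used for normal forms by P\'erez-Marco \cite{PM}. To bring a large solution close to a Maxwellian we combine the square root form of the entropy production \cite{GSR}, the test function method \cite{MP}, and a passage from integral to pointwise smallness as in \cite{DHWY}. We then work in a space of the type introduced in \cite{GMM}, add a damping term as in \cite{UYY}, and recover the solution from its low frequencies by a contraction. That such a recovery yields analyticity is familiar from the study of attractors \cite{HR}.

Section \ref{S2} describes the model and the expansion, and Section \ref{S3} states the results. Linear estimates are collected in Section \ref{S4}. The upper and lower bounds on the series are proved in Sections \ref{S5} and \ref{S6}. Sections \ref{S7} and \ref{S8} show that solutions are normal.

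\section{Model\label{S2}}

In this section we fix the notation, recall what is needed from \cite{Be}, and define the expansion.

There are $s$ species, with masses $m_{\alpha}$ and numbers of internal degrees of freedom $\delta_{\alpha}$. We put $\delta_{\alpha}=0$ for a monatomic species and assume $\delta_{\alpha}\geq2$ for a polyatomic one. The state of a molecule is $Z=(\alpha,\xi,I)$, with velocity $\xi\in\R^{3}$ and internal energy $I\geq0$, where $I=0$ for monatomic species. Integration in $dZ$ means summation over $\alpha$ and integration in $d\xi$ or $d\xi\,dI$. We write
\[
m=m_{\alpha},\qquad w=\left(\tfrac12m|\xi|^{2}+I\right)^{1/2},\qquad\Zb=1+w,\qquad\hx=(1,\xi).
\]
With $z=(t,x)\in\R^{4}$, the Boltzmann equation for $F=F(z,Z)$ is
\begin{equation}
\T F=Q(F,F),\qquad\T=\hx\cdot\nabla_{z}=\partial_{t}+\xi\cdot\nabla_{x}.\label{BE}
\end{equation}
Thus the mean free path and the mean free time are of order one.

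\subsection{Collision operator\label{S2.1}}

Two molecules $Z$ and $Z_{*}$, of species $\alpha$ and $\beta$, collide at the rate
\[
B(Z,Z_{*})=c_{\alpha\beta}\sqrt{E},\qquad E=\tfrac12\mu|\xi-\xi_{*}|^{2}+I+I_{*},\qquad\mu=\frac{mm_{*}}{m+m_{*}},
\]
where $c_{\alpha\beta}=c_{\beta\alpha}>0$. They keep their species and leave with $I'=pE$, $I'_{*}=p_{*}E$, and
\[
\xi'=\frac{m\xi+m_{*}\xi_{*}}{m+m_{*}}+\frac{\sqrt{2\mu p_{0}E}}{m}\,\omega,\qquad
\xi'_{*}=\frac{m\xi+m_{*}\xi_{*}}{m+m_{*}}-\frac{\sqrt{2\mu p_{0}E}}{m_{*}}\,\omega.
\]
Here $\omega$ is uniformly distributed on the unit sphere. The fractions $(p_{0},p,p_{*})$ have a density proportional to $p_{0}^{1/2}p^{\delta_{\alpha}/2-1}p_{*}^{\delta_{\beta}/2-1}$ on the simplex $p_{0}+p+p_{*}=1$. The fraction of a monatomic molecule is zero, and its factor is omitted. This is the model of \cite[Section 3]{Be} with $\eta=0$.

Let $\Ex$ denote the mean over $\omega$ and the fractions. The collision operator, in symmetric bilinear form, is given by
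\begin{gather*}
Q(f,g)=Q^{+}(f,g)-\tfrac12(\nu_{f}g+\nu_{g}f),\qquad\nu_{f}(Z)=\int B(Z,Z_{*})f_{*}\,dZ_{*},\\
\int Q^{+}(f,g)\varphi\,dZ=\frac12\iint fg_{*}B\,\Ex[\varphi'+\varphi'_{*}]\,dZ\,dZ_{*}.
\end{gather*}
We use the complex spaces
\[
X=L^{1}(\Zb^{k}dZ),\qquad X_{-}=L^{1}(\Zb^{k-1}dZ),
\]
with norms $\|\cdot\|$ and $\|\cdot\|_{-}$. The exponent $k\geq16$ is any number large enough for Lemma \ref{L1} below; the threshold depends only on $m_{\alpha}$, $\delta_{\alpha}$, and $c_{\alpha\beta}$. Since $B$, $\langle Z'\rangle$, and $\langle Z'_{*}\rangle$ are at most $C\Zb\langle Z_{*}\rangle$, both parts of $Q$ are bounded from $X\times X$ to $X_{-}$. Multiplication by $\xi$ is bounded from $X$ to $X_{-}$ as well.

\subsection{Collision invariants and Maxwellian distributions\label{S2.2}}

The collision invariants are spanned by the $s+4$ components of
\[
\psi=(\mathbf{1}_{\alpha=1},\dots,\mathbf{1}_{\alpha=s},m\xi,w^{2}).
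\]
The \emph{hydrodynamic fields} of $F$ are $U=(\psi,F)=\int\psi F\,dZ$. They are in one-to-one correspondence with the densities $n_{\alpha}$, the velocity $u$, and the temperature $T$ of the Maxwellian
\[
M[U]=n_{\alpha}\left(\frac{m}{2\pi T}\right)^{3/2}e^{-m|\xi-u|^{2}/(2T)}\;\frac{I^{\delta_{\alpha}/2-1}e^{-I/T}}{\Gamma(\delta_{\alpha}/2)T^{\delta_{\alpha}/2}}
\]
with the same fields. The last factor is absent for monatomic species. Let $\mathcal{U}$ be the set of states with $T>0$ and all $n_{\alpha}>0$. The map $U\mapsto M[U]\in X$ is holomorphic in a complex neighborhood of $\mathcal{U}$.

For a Maxwellian $M$, define a measure on collisions by
\[
\int\varphi\,d\mathsf{A}=\iint MM_{*}B\,\Ex[\varphi]\,dZ\,dZ_{*}.
\]
By microreversibility, it is invariant under the exchange of $(Z,Z_{*})$ with $(Z',Z'_{*})$. The entropy production of $F=Mf\geq0$ is
\[
D(F)=\frac14\int(f'f'_{*}-ff_{*})\log\frac{f'f'_{*}}{ff_{*}}\,d\mathsf{A},
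\]
which does not depend on the choice of $M$. By the $\mathcal{H}$-theorem, a nonnegative $F\in X$ with fields $U\in\mathcal{U}$ and $D(F)=0$ equals $M[U]$; see \cite{BDLP,DMS} and \cite[Section 2.2]{Be}.

\subsection{Linearized collision operator\label{S2.3}}

Put $L_{U}h=-2Q(M[U],h)$. For a reference state $U_{0}$ we abbreviate $M=M[U_{0}]$, $\nu=\nu_{M}$, and
\[
L=L_{U_{0}}=\nu-K,\qquad Kh=2Q^{+}(M,h)-\nu_{h}M.
\]
Let $\E:\C^{s+4}\to X$ be the derivative of $M[U]$ at $U_{0}$, and let $\Pi h=\E(\psi,h)$. Then $\Pi$ is the projection onto the span of $\psi M$ that is orthogonal in $\mathfrak{h}=L^{2}(dZ/M)$. We denote the inner product and norm of $\mathfrak{h}$ by $(\cdot,\cdot)_{M}$ and $\|\cdot\|_{M}$.

\begin{proposition}[{\cite[Sections 2.3 and 3]{Be}}]\label{P1}
Let $U_{0}\in\mathcal{U}$. Then $K$ is compact and self-adjoint on $\mathfrak{h}$, and $c\Zb\leq\nu\leq C\Zb$. The kernel of $L$ in $\mathfrak{h}$ is the range of $\Pi$, and for $h=Mf$
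\begin{equation}
(h,Lh)_{M}=\frac14\int|f'+f'_{*}-f-f_{*}|^{2}d\mathsf{A}\geq c\|\nu^{1/2}(1-\Pi)h\|_{M}^{2}.\label{gap}
\end{equation}
\end{proposition}

In \cite{Be} this is stated for $u=0$ and $T=1$. The general case follows by translation and scaling, with constants that are locally uniform in $U_{0}$. In Section \ref{S4} we deduce the following version with polynomial weights.

\begin{proposition}\label{P2}
Let $U_{0}\in\mathcal{U}$. Then $L$ is an isomorphism from $\{h\in X:(\psi,h)=0\}$ onto $\{g\in X_{-}:(\psi,g)=0\}$. If there is a monatomic species, this remains true when the densities of all polyatomic species are zero.
\end{proposition}

It follows that $L_{U}^{-1}$ exists and is holomorphic for complex $U$ near such states.

\subsection{Chapman--Enskog expansion\label{S2.4}}

One looks for a formal solution of $\eps\T F=Q(F,F)$ of the form
\begin{equation}
F=\sum_{n\geq0}\eps^{n}F_{n}[U],\qquad\partial_{t}U=\sum_{n\geq0}\eps^{n}V_{n}[U],\qquad V_{n}[U]=-\nabla_{x}\cdot(\xi\psi,F_{n}[U]),\label{CE}
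\end{equation}
with $F_{0}[U]=M[U]$ and $(\psi,F_{n}[U])=0$ for $n\geq1$. Let $\partial^{(j)}F_{i}$ be the derivative of $F_{i}[U]$ in the direction $V_{j}[U]$. Equating powers of $\eps$ gives
\begin{equation}
L_{U}F_{n+1}=\sum_{i=1}^{n}Q(F_{i},F_{n+1-i})-\xi\cdot\nabla_{x}F_{n}-\sum_{i=0}^{n}\partial^{(n-i)}F_{i}.\label{rec}
\end{equation}
The fields of the right-hand side vanish by the definition of $V_{n}$. Hence, by Proposition \ref{P2}, the recursion determines all terms. The term $F_{n}[U](x)$ is a polynomial in the spatial derivatives of $U$ at $x$, with $n$ derivatives in each monomial. Its coefficients are holomorphic functions of $U(x)$ with values in $X$.

\section{Main Results\label{S3}}

We state two theorems on the series, followed by two theorems on solutions. Throughout, $U_{0}$ belongs to a fixed compact set $\mathcal{K}\subset\mathcal{U}$. We denote by $\Omega_{r}$ the real cube $\{|z|_{\infty}<r\}$ and by $\D_{r}$ the complex polydisc $\{|z|_{\infty}<r\}$, in dimension three or four according to the context.

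\begin{theorem}\label{T1}
There are $a_{1},C>0$ such that, if $W=W(x)$ is holomorphic and $|W-U_{0}|\leq a_{1}$ in $\D_{r}$, then
\[
\|F_{n}[W](0)\|\leq(C/r)^{n}\,n!\qquad\text{for all }n\geq1.
\]
\end{theorem}

Since $r$ may be small, this applies at every point of every real analytic field with values in $\mathcal{U}$. The factorial cannot be improved.

\begin{theorem}\label{T2}
Let $W$ have constant densities $n_{\alpha}>0$, constant temperature $T>0$, and velocity $u=Ax$, where $A$ is a real $3\times3$ matrix. Let $P_{n}=\int m\,\xi\otimes\xi\,F_{n}[W](0)\,dZ$ be the term of order $n$ of the stress tensor. Then
\begin{equation}
0<\limsup_{n\to\infty}\left(|P_{n}|/n!\right)^{1/n}<\infty\label{div}
\end{equation}
in each of the following cases:

(i) for all $n_{\alpha}$ and $T$ and almost every $A$, if all species are monatomic;

(ii) for all $T$ and almost every $(n_{1},\dots,n_{s},A)$, if at least one species is monatomic.

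\noindent In particular, $\sum\eps^{n}P_{n}$ then diverges for every $\eps\neq0$.
\end{theorem}

Now fix $G=\Theta\Zb^{-k-7}$, where $\Theta$ is arbitrary but so large that $M[U_{0}]\leq G$ for $U_{0}\in\mathcal{K}$. All constants below depend only on the model, $k$, $\mathcal{K}$, and $\Theta$.

\begin{definition}
A bounded solution in an open subset of $\R^{4}$ is a measurable function $F$, with $0\leq F\leq G$, that satisfies (\ref{BE}) there in the sense of distributions.
\end{definition}

Such a solution is absolutely continuous along almost every characteristic. We use its representative that is continuous in $t$ with values in $L^{1}_{\mathrm{loc}}(dx;X)$. Pointwise estimates then hold for every $t$ and almost every $x$.

\begin{theorem}\label{T3}
There are $a_{0},b,c,C,\ell_{0}>0$ with the following property. Let $\ell\geq\ell_{0}$, and let $F$ be a bounded solution in $\Omega_{\ell}$ with fields $U$. Assume that there is a holomorphic function $\widetilde U$ on $\D_{\ell}$ such that
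\begin{equation}
|\widetilde U-U_{0}|\leq a_{0}\ \text{ in }\D_{\ell},\qquad|\widetilde U-U|\leq e^{-\ell}\ \text{ in }\Omega_{\ell}.\label{ana}
\end{equation}
Then, for $1\leq N\leq b\ell$ and $(t,x)\in\Omega_{\ell/20}$,
\begin{equation}
\Big\|F(t,x)-\sum_{n<N}F_{n}[\widetilde U(t,\cdot)](x)\Big\|\leq C\left(\frac{N}{2b\ell}\right)^{N}+Ce^{-c\ell}.\label{main}
\end{equation}
For $N=\lfloor b\ell\rfloor$ the error is exponentially small in $\ell$.
\end{theorem}

The central point is that assumption (\ref{ana}) follows from a bound on the oscillation of the fields alone.

\begin{theorem}\label{T4}
There are $C_{0},\ell_{1}>0$ with the following property. Let $\ell\geq\ell_{1}$, and let $F$ be a bounded solution in $\Omega_{C_{0}\ell^{3}}$ whose fields satisfy
\[
|U-U_{0}|\leq\ell^{-7}\quad\text{in }\Omega_{C_{0}\ell^{3}}.
\]
Then there is a holomorphic $\widetilde U$ satisfying (\ref{ana}), and hence (\ref{main}) holds.
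\end{theorem}

We do not claim that the exponents $3$ and $7$ are optimal. In the hydrodynamic scaling the theorem takes the following form.

\begin{corollary}\label{C1}
Let $0\leq F^{\eps}\leq G$ solve $\eps\T F^{\eps}=Q(F^{\eps},F^{\eps})$ in a fixed open set. Assume that the fields $U^{\eps}$ take values in $\mathcal{K}$ and that, for some $0<\gamma\leq1$,
\[
|U^{\eps}(z)-U^{\eps}(z')|\leq C(\eps+|z-z'|)^{\gamma}.
\]
Put $\beta=\gamma/(7+3\gamma)$. Then, for small $\eps$, there are an integer $N$ comparable to $\eps^{-\beta}$ and, near each point, an analytic field $\widetilde U^{\eps}$ such that
\[
|U^{\eps}-\widetilde U^{\eps}|+\Big\|F^{\eps}-\sum_{n<N}\eps^{n}F_{n}[\widetilde U^{\eps}]\Big\|\leq C\exp(-c\eps^{-\beta}),
\]
uniformly on compact subsets.
\end{corollary}

\begin{proof}
Rescale $z=z_{0}+\eps z'$, and take $U_{0}=U^{\eps}(z_{0})$ and $\ell=c\eps^{-\beta}$. The fields differ from $U_{0}$ by at most $C(\eps\ell^{3})^{\gamma}$ in $\Omega_{C_{0}\ell^{3}}$. This is less than $\ell^{-7}$ if $c$ is small, so Theorem \ref{T4} applies. The factor $\eps^{n}$ appears on returning to the original variables.
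\end{proof}

For hard spheres, the assumptions hold with $\gamma=1$ for the nonnegative solutions constructed in \cite{Ni,GJJ}. Since the norm of $X$ controls the stress tensor and the heat flux, the conservation laws close with the same accuracy. The next consequence is a quantitative form of Hilbert's principle that the fields at one instant determine the distribution function.

\begin{corollary}\label{C2}
Let $F$ and $F^{\sharp}$ both satisfy the assumptions of Theorem \ref{T4}. If their fields coincide at $t=0$ for $|x|_{\infty}<\ell$, then
\[
\|F(0,x)-F^{\sharp}(0,x)\|\leq Ce^{-c\ell}\quad\text{for }|x|_{\infty}<\ell/20.
\]
\end{corollary}

\begin{proof}
The two constants theorem, applied to one variable at a time, gives an absolute $\vartheta>0$ such that every holomorphic $f$ with values in a Banach space satisfies
\begin{equation}
\sup_{\D_{r/2}}\|f\|\leq\Big(\sup_{\Omega_{r}}\|f\|\Big)^{\vartheta}\Big(\sup_{\D_{r}}\|f\|\Big)^{1-\vartheta}.\label{two}
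\end{equation}
Hence $\widetilde U(0,\cdot)$ and $\widetilde U^{\sharp}(0,\cdot)$ differ by at most $Ce^{-c\ell}$ in $\D_{\ell/2}$. We may assume that $a_{0}\leq a_{1}/2$ and that $b$ is small. By Theorem \ref{T1}, the sum $\sum_{n<\lfloor b\ell\rfloor}F_{n}[W](x)$ is then a holomorphic function of $W$ on the ball $\sup_{\D_{\ell/2}}|W-U_{0}|<a_{1}$, bounded independently of $\ell$. It is therefore uniformly Lipschitz on the ball of radius $a_{0}$, and (\ref{main}) gives the claim.
\end{proof}

\section{Linear estimates\label{S4}}

Here we prove Proposition \ref{P2} and invert a damped version of $\T+L$ on the whole of space-time. We write $\delta_{Z}$ for the Dirac mass at $Z$.

\begin{lemma}\label{L1}
(i) For $g\in X$, the map $Z\mapsto Q^{+}(g,\delta_{Z})$ is continuous with values in $X_{-}$. In particular, $Q^{+}(g,\cdot)$ is an integral operator.

(ii) If $k$ is large, then for every nonzero Maxwellian $M\geq0$ we have $K=\nu S+K_{0}$, where $K_{0}:X\to X_{-}$ has finite rank and $S$ is an integral operator. The absolute value of the kernel of $S$ defines an operator of norm at most $1/2$ on $X$.
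\end{lemma}

\begin{proof}
(i) Fix $Z$. Each outgoing state is a smooth function of $Z_{*}$, $\omega$, and the fractions, on the set where $\xi_{*}\neq\xi$ and $p_{0}>0$. This function depends continuously on $Z$, locally in $C^{1}$. It is a submersion wherever $\omega$ is not parallel to $\xi_{*}-\xi$. Indeed, rotations of these two vectors move the outgoing velocity in two different planes and leave the internal energy fixed, while the internal energy of a polyatomic molecule is changed by its fraction. By the implicit function theorem, the image of a continuous density supported near such a point is a density that depends continuously on $Z$. These points have full measure. A partition of unity and an approximation in $L^{1}$ with the weight $\langle Z_{*}\rangle^{k}$ give the claim.

(ii) The norm on $X$ of an integral operator $S$ is the essential supremum of $\Zb^{-k}\|S\delta_{Z}\|$, and it is unchanged if the kernel is replaced by its absolute value. Let
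\[
q_{k}=\sup\left\{\Ex[(w')^{k-1}+(w'_{*})^{k-1}]:w=1,\ w_{*}=0\right\}.
\]
In these collisions $(w')^{2}+(w'_{*})^{2}=1$, and both terms are almost surely positive. By Dini's theorem, $q_{k}$ decreases to zero. For large $w$, the ratio $\nu/(w\sum n_{\alpha})$ lies between two positive constants that depend only on the model. The collision rule is invariant under $(\xi,I)\mapsto(\lambda\xi,\lambda^{2}I)$, and the term $\nu_{h}M$ contributes only $O(\Zb)$ to $\|\nu^{-1}K\delta_{Z}\|$. Dominated convergence in $Z_{*}$ therefore gives
\[
\limsup_{w\to\infty}\Zb^{-k}\|\nu^{-1}K\delta_{Z}\|\leq C_{*}q_{k},
\]
where $C_{*}$ depends only on the model. Take $k$ with $C_{*}q_{k}\leq1/4$. On a large compact set $\{w\leq R\}$, use (i) to approximate $Z\mapsto K\delta_{Z}$ uniformly by a step function. This step function, extended by zero, is the kernel of $K_{0}$.
\end{proof}

\begin{lemma}\label{L2}
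Let $U_{0}\in\mathcal{K}$ and $\kappa_{1}>0$. For $\kappa\in\R^{4}$ with $|\kappa|\leq\kappa_{1}$ and $0\leq\tau\leq1$, not both zero, the operator $A_{\tau}=i\kappa\cdot\hx+L+\tau\Pi$ is invertible from $X$ to $X_{-}$, and
\[
\|A_{\tau}^{-1}\|_{X_{-}\to X}\leq\frac{C(\kappa_{1})}{\tau+|\kappa|^{2}}.
\]
\end{lemma}

\begin{proof}
First let $\tau=1$. As a map from $\nu^{-1}\mathfrak{h}$ to $\mathfrak{h}$, $A_{1}$ is a compact perturbation of the isomorphism $\nu+i\kappa\cdot\hx$. It is injective by (\ref{gap}), and hence onto. As a map from $X$ to $X_{-}$ it is Fredholm of index zero, by Lemma \ref{L1} and $|\nu+i\kappa\cdot\hx|\geq\nu$. Its range contains the dense subspace $\mathfrak{h}$, so it is invertible. The inverse is continuous in $(\kappa,U_{0})$, and thus uniformly bounded.

For general $\tau$ consider $J=1-(1-\tau)\Pi A_{1}^{-1}$ on the finite dimensional range of $\Pi$. If $J$ is invertible, then
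\[
A_{\tau}^{-1}=A_{1}^{-1}+(1-\tau)A_{1}^{-1}J^{-1}\Pi A_{1}^{-1}.
\]
Let $e=\Pi e$, $f=A_{1}^{-1}e\in\nu^{-1}\mathfrak{h}$, and $g=Je=A_{\tau}f$. Put $f^{\perp}=f-\Pi f$. The real part of $(f,g)_{M}$ gives
\[
c\|\nu^{1/2}f^{\perp}\|_{M}^{2}+\tau\|\Pi f\|_{M}^{2}\leq\|g\|_{M}\|\Pi f\|_{M}.
\]
For $\kappa\neq0$, multiplication by $\kappa\cdot\hx$ is injective on the range of $\Pi$. By homogeneity in $\kappa$ and the equation $A_{\tau}f=g$,
\[
c|\kappa|\,\|\Pi f\|_{M}\leq\|\nu^{-1/2}(\kappa\cdot\hx)\Pi f\|_{M}\leq C\left(\|g\|_{M}+\tau\|\Pi f\|_{M}+\|\nu^{1/2}f^{\perp}\|_{M}\right).
\]
Together these inequalities yield $(\tau+|\kappa|^{2})\|\Pi f\|_{M}\leq C\|g\|_{M}$. Since $e=g+(1-\tau)\Pi f$, we obtain $\|J^{-1}\|\leq C/(\tau+|\kappa|^{2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
For $U_{0}\in\mathcal{U}$, use Lemma \ref{L2} with $\kappa=0$ and $\tau=1$.

Now let the polyatomic densities vanish. By Lemma \ref{L1}, $L$ is still Fredholm of index zero, and its kernel contains the range of $\E$. So it suffices to show that a real $\chi\in X_{-}^{*}$ annihilating the range of $L$ is a collision invariant. By the first part, applied to the monatomic species alone, we may subtract an invariant and assume that $\chi=0$ on those species.

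Let $\alpha$ be polyatomic, and let $M^{1}$ be the Maxwellian of this species with unit density and the same $u$ and $T$. The identity $\int\chi L(\chi M^{1})\,dZ=0$ and microreversibility give
\[
\iint M^{1}M_{*}B\,\Ex[(\chi'-\chi)^{2}]\,dZ\,dZ_{*}=0.
\]
Given $Z$ and $Z'$ of species $\alpha$ with $\xi'\neq\xi$ and $I'>0$, the conservation laws for a collision with a monatomic partner are satisfied for all $\xi_{*}$ in a plane orthogonal to $\xi'-\xi$. The submersion condition of Lemma \ref{L1} fails at only one point of this plane. Thus the transition density from $Z$ to $Z'$ is positive almost everywhere, and $\chi$ is constant on the species $\alpha$.
\end{proof}

For functions of $(z,Z)$ define
\[
\|f\|_{Y(\Omega)}=\Big\|\operatorname*{ess\,sup}_{z\in\Omega}|f(z,\cdot)|\Big\|,\qquad Y=Y(\R^{4}),
\]
and define $Y_{-}$ in the same way from $X_{-}$. Since the two parts of $Q$ have a sign, $Q$ is bounded from $Y\times Y$ to $Y_{-}$. For $0<\rho\leq1$, let $j_{\rho}$ be the Gaussian on $\R^{4}$ with Fourier transform $e^{-|\kappa|^{2}/\rho^{2}}$, and put
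\[
\A_{\rho}f=\T f+Lf+\rho^{2}j_{\rho}*\Pi f.
\]

\begin{lemma}\label{L3}
For $g\in Y_{-}$, the equation $\A_{\rho}f=g$ has exactly one solution $f\in Y$. There is $c_{0}>0$ such that
\begin{equation}
\|\varpi f\|_{Y}\leq\Lambda_{\rho}\|\varpi g\|_{Y_{-}},\qquad\Lambda_{\rho}=C\rho^{-4}\sqrt{\log(2/\rho)}\geq1,\label{inv}
\end{equation}
for every bounded weight $\varpi(z)>0$ with $|\nabla\log\varpi|\leq c_{0}\rho^{2}$.
\end{lemma}

\begin{proof}
The inverse of $\T+\nu$ on bounded functions is
\[
\mathcal{R}g(z,Z)=\int_{0}^{\infty}e^{-\nu\sigma}g(z-\sigma\hx,Z)\,d\sigma.
\]
Since $|\hx|\leq C\nu$, there is $\gamma_{0}>0$ with $\nu-\gamma_{0}|\hx|\geq2\nu/3$. For weights with $|\nabla\log\varpi|\leq\gamma_{0}$, the operator $\mathcal{R}\nu S$ then has norm at most $3/4$. Hence $\mathcal{B}=\T+\nu-\nu S$ has the bounded inverse $\sum_{n}(\mathcal{R}\nu S)^{n}\mathcal{R}$.

Factor the finite rank operators $K_{0}$ and $\Pi$ to write
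\[
\A_{\rho}f=\mathcal{B}f-\Phi(\mathsf{b}*\Psi f),\qquad\Psi:X\to\C^{d},\quad\Phi:\C^{d}\to X_{-}.
\]
Here $\mathsf{b}$ is a diagonal matrix whose entries are the Dirac mass at the origin or $-\rho^{2}j_{\rho}$. The operator $\Psi\mathcal{B}^{-1}\Phi$ is a convolution with a matrix $\mathsf{m}_{0}\in L^{1}(e^{\gamma_{0}|z|}dz)$. Indeed, the term of index $n$ in its series is the image, under $z=\sum_{i=0}^{n}\sigma_{i}\hx_{i}$, of an absolutely continuous measure in the variables $(\sigma_{i},Z_{i})$. This image is absolutely continuous, and its weighted mass is at most $C(3/4)^{n}$. With $\mathsf{m}=\mathsf{m}_{0}*\mathsf{b}$, the equation $\A_{\rho}f=g$ is equivalent to
\[
f=\mathcal{B}^{-1}\big(g+\Phi(\mathsf{b}*y)\big),\qquad y-\mathsf{m}*y=\Psi\mathcal{B}^{-1}g.
\]
It remains to invert $1-\mathsf{m}$ in the convolution algebra of measures with the weight $e^{\gamma|z|}$, where $\gamma=c_{0}\rho^{2}$.

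The mass of $\mathsf{b}$ with the weight $e^{4\gamma|z|}$ is bounded uniformly in $\rho$. Approximating $\mathsf{m}_{0}$ by a smooth function of compact support, we obtain $\mathsf{m}=\mathsf{m}_{1}+\mathsf{m}_{2}$, where $\mathsf{m}_{1}$ has mass at most $1/2$ with that weight and
\[
|\widehat{\mathsf{m}}_{2}(\kappa)|\leq C(1+|\kappa|)^{-3}\quad\text{for }|\operatorname{Im}\kappa|\leq4\gamma.
\]
In this tube, $|\widehat{\mathsf{m}}|\leq3/4$ for $|\operatorname{Re}\kappa|\geq\kappa_{1}$, with $\kappa_{1}$ independent of $\rho$ and of small $c_{0}$. For $|\operatorname{Re}\kappa|\leq\kappa_{1}$ we use the identity
\[
(1-\widehat{\mathsf{m}})^{-1}=1+\Psi A(\kappa)^{-1}\Phi\widehat{\mathsf{b}},\qquad A(\kappa)=i\kappa\cdot\hx+L+\rho^{2}e^{-\kappa\cdot\kappa/\rho^{2}}\Pi.
\]
For real $\kappa$, Lemma \ref{L2} gives $\|A(\kappa)^{-1}\|\leq C/(\rho^{2}+|\kappa|^{2})$. In the tube, $A(\kappa)$ differs from $A(\operatorname{Re}\kappa)$ by at most $C\gamma$, so the bound persists if $c_{0}$ is small.

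Consequently $\widehat{\mathsf{r}}=(1-\widehat{\mathsf{m}})^{-1}\widehat{\mathsf{m}}_{2}$ is holomorphic in the tube. On each plane $\operatorname{Im}\kappa=\mathrm{const}$, the square of its $L^{2}$ norm is at most
\[
C+C\int_{|\kappa|\leq\kappa_{1}}\frac{d^{4}\kappa}{(\rho^{2}+|\kappa|^{2})^{2}}\leq C\log(2/\rho).
\]
Plancherel's theorem, on the eight planes where $\operatorname{Im}\kappa$ is $\pm4\gamma$ times a coordinate vector, gives $\|e^{2\gamma|z|}\mathsf{r}\|_{L^{2}}^{2}\leq C\log(2/\rho)$. By the Cauchy--Schwarz inequality,
\[
\|e^{\gamma|z|}\mathsf{r}\|_{L^{1}}\leq C\gamma^{-2}\sqrt{\log(2/\rho)}.
\]
The inverse of $1-\mathsf{m}$ is $(1+\mathsf{r})*(1-\mathsf{m}_{1})^{-1}$, which proves (\ref{inv}).

Finally, a small change of $U_{0}$ changes $L$ by a term that can be included in $\nu S$, and it changes $\Phi$ slightly. This alters $\mathsf{m}_{0}$ by a measure of small weighted mass, which can be included in $\mathsf{m}_{1}$. Hence the constants are uniform on $\mathcal{K}$.
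\end{proof}

\section{Bounds on the expansion\label{S5}}

We now prove Theorem \ref{T1}, along with a stability estimate needed in Section \ref{S8}. A direct estimate of (\ref{rec}) would lose one factor $n$ for the derivative in $x$ and another for the derivative in $U$. We avoid this by passing to a problem in space and time.

\begin{lemma}\label{L4}
Let $W$ be holomorphic near $x=0$, with $W(0)$ close to a state as in Proposition \ref{P2}. There is exactly one formal power series $F$ in $(\eps,t,x)$, with coefficients in $X$ and constant term $M[W(0)]$, such that
\begin{equation}
\eps\T F=Q(F,F),\qquad(\psi,F)|_{t=0}=W.\label{formal}
\end{equation}
At $t=0$ it equals $\sum\eps^{n}F_{n}[W]$. The linearization of (\ref{formal}) around $F$ also has at most one formal solution.
\end{lemma}

\begin{proof}
The second equation in (\ref{CE}), with $U|_{t=0}=W$, determines all time derivatives of a formal series $U$. By (\ref{rec}), the first formula in (\ref{CE}) then gives a solution.

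The difference $e$ of two solutions $F$ and $F^{\sharp}$ satisfies
\[
\eps\T e=Q(F+F^{\sharp},e),\qquad(\psi,e)=-\mathcal{J}e,\qquad\mathcal{J}e:=\int_{0}^{t}\nabla_{x}\cdot(\xi\psi,e)\,dt'.
\]
Order the monomials by their degree in $\eps$, then in $t$, and then in $x$. If $e\neq0$, let $e_{0}\neq0$ be the coefficient of a lowest monomial in $e$. The second identity gives $(\psi,e_{0})=0$, and the first gives $L_{W(0)}e_{0}=0$. Hence $e_{0}=0$, a contradiction. For the linearized problem, replace $F+F^{\sharp}$ by $2F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For power series in $(t,x)$ with coefficients in $X$, and likewise in $X_{-}$, put
\[
|h|_{\sigma}=\sum_{n\geq0}\frac{\sigma^{n}}{n!}\max_{j+|\beta|=n}\lambda^{-j}\|\partial_{t}^{j}\partial_{x}^{\beta}h(0)\|,
\]
where $\lambda\geq1$ will be fixed below. By Cauchy's estimates, $|h|_{r/2}\leq2\sup_{\D_{r}}\|h\|$. Leibniz' rule gives
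\[
|L^{-1}Q(h,g)|_{\sigma}\leq C|h|_{\sigma}|g|_{\sigma}.
\]
The operator $\mathcal{J}$ replaces one time derivative by one space derivative, so
\[
|\E\mathcal{J}h|_{\sigma}\leq C\lambda^{-1}|h|_{\sigma}.
\]
Fix $\lambda$ so that the last constant is at most $1/4$. There is then $a_{2}>0$, independent of $\sigma$, such that for $|f|_{\sigma}\leq a_{2}$ the equation
\[
h=f-\E\mathcal{J}h+L^{-1}Q(h,h)
\]
has a unique solution $h=\mathcal{N}(f)$ with $|h|_{\sigma}\leq2a_{2}$. The map $\mathcal{N}$ is holomorphic, vanishes at zero, and has Lipschitz constant at most $2$.

Let $\mathcal{D}=-L^{-1}(1-\Pi)\T$. The factor $\xi$ in $\T$ is compensated by $L^{-1}:X_{-}\to X$. Since $|h|_{\sigma}$ is convex in $\sigma$,
\[
|\mathcal{D}h|_{\sigma'}\leq C_{1}\frac{d}{d\sigma'}|h|_{\sigma'}\leq\frac{C_{1}}{\sigma-\sigma'}|h|_{\sigma}\qquad\text{for }\sigma'<\sigma.
\]
With $h=F-M$ and $f=\E(W-U_{0})$, problem (\ref{formal}) takes the form
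\begin{equation}
h=\mathcal{N}(f+\eps\mathcal{D}h).\label{fix}
\end{equation}
Choose $a_{1}$ so small that $|f|_{r/2}\leq a_{2}/4$. Given $N\geq1$, define
\[
\eps_{N}=\frac{r}{16C_{1}N},\qquad\sigma_{i}=\frac r2-\frac{ir}{4N},\qquad h^{0}=0,\qquad h^{i}=\mathcal{N}(f+\eps\mathcal{D}h^{i-1}).
\]
For $1\leq i\leq N$ we have
\begin{equation}
|\eps\mathcal{D}h|_{\sigma_{i}}\leq\frac{|\eps|}{4\eps_{N}}|h|_{\sigma_{i-1}}.\label{step}
\end{equation}
By induction, $h^{i}$ is holomorphic for $|\eps|\leq\eps_{N}$, with $|h^{i}|_{\sigma_{i}}\leq a_{2}$ and $h^{i}-h^{i-1}=O(\eps^{i-1})$.

As formal series the $h^{i}$ do not depend on $N$. Their coefficients stabilize and define a formal solution of (\ref{fix}), and hence of (\ref{formal}). Its constant term is the small solution of $h=f(0)+L^{-1}Q(h,h)$, which is $M[W(0)]-M$. By Lemma \ref{L4},
\begin{equation}
M+h^{N}(0)=\sum_{n<N}\eps^{n}F_{n}[W](0)+O(\eps^{N}),\qquad\|h^{N}(0)\|\leq a_{2}\ \text{ for }|\eps|\leq\eps_{N}.\label{taylor}
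\end{equation}
Cauchy's estimate in $\eps$, with $N=n+1$, gives $\|F_{n}[W](0)\|\leq a_{2}\eps_{n+1}^{-n}\leq(C/r)^{n}n!$.
\end{proof}

The proof uses only Proposition \ref{P2}, so it also applies at the states with vanishing polyatomic densities. The same iteration controls approximate solutions.

\begin{lemma}\label{L5}
There are $a_{3},C>0$ with the following property. Let $r\geq1$ and $r\eta\leq a_{3}$. Let $W$ be as in Theorem \ref{T1}, and let $H:\D_{r}\to X$ be holomorphic in $(t,x)$, with
\[
\|H\|\leq a_{3},\qquad\|\T H+LH-Q(H,H)\|_{-}\leq\eta,\qquad|U_{0}+(\psi,H)|_{t=0}-W|\leq\eta.
\]
If $\eps_{N}\geq2$, then
\[
\Big\|M+H(0)-\sum_{n<N}F_{n}[W](0)\Big\|\leq C\eps_{N}^{-N}+Cr\eta.
\]
\end{lemma}

\begin{proof}
Apply $L^{-1}(1-\Pi)$ to the residual, and integrate its fields in time. For small $a_{3}$ this gives $H=\mathcal{N}(f+e+\mathcal{D}H)$ with $|e|_{r/2}\leq Cr\eta$. Take $\eps=1$ in the iteration. By (\ref{step}),
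\[
|H-h^{i}|_{\sigma_{i}}\leq2|e|_{r/2}+(2\eps_{N})^{-1}|H-h^{i-1}|_{\sigma_{i-1}}.
\]
Hence $\|H(0)-h^{N}(0)\|\leq Cr\eta+C\eps_{N}^{-N}$. By Cauchy's estimates, the Taylor remainder in (\ref{taylor}) at $\eps=1$ is at most $2a_{2}\eps_{N}^{-N}$.
\end{proof}

\section{Divergence\label{S6}}

The subject of this section is Theorem \ref{T2}. The upper bound in (\ref{div}) follows from Theorem \ref{T1}.

\begin{proof}[Proof of Theorem \ref{T2}]
\textbf{I. An explicit derivative.} Assume that all species are monatomic, and let $M=M[W(0)]$, which is at rest. Take $A=\mathrm{Id}+\lambda\Sigma$, where $\Sigma\neq0$ is symmetric and traceless. The coefficients of the formal solution in Lemma \ref{L4} are polynomials in $\lambda$. Put
\[
r=1+t,\qquad v=r\xi-x,\qquad\varphi(v)=\frac mT(v\cdot\Sigma v)M(v).
\]
Then $\T v=0$, $\T(x/r)=v/r^{2}$, and $(\psi,\varphi)=0$. For $\lambda=0$ the formal solution is $M(v)$, since this is a local Maxwellian annihilated by $\T$ with the correct initial fields.

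We look for the derivative with respect to $\lambda$ at $\lambda=0$ in the form
\begin{equation}
\frac{m}{Tr}(v\cdot\Sigma x)M(v)+\sum_{n\geq1}\eps^{n}h_{n}(t,v),\qquad(\psi,h_{n})=0.\label{lin}
\end{equation}
This has the correct initial fields, and its first term lies in the kernel of the collision operator linearized at $M(v)$. For hard spheres, the substitution $\xi\mapsto v$ multiplies $Q$ by $r^{-4}$. The linearized equation therefore reduces to
\[
Lh_{1}=-r^{2}\varphi,\qquad Lh_{n+1}=-r^{4}\partial_{t}h_{n},
\]
with the solution
\[
h_{n}=(-1)^{n}\prod_{j=1}^{n-1}(3j-1)\;r^{3n-1}L^{-n}\varphi.
\]
If $\overline U(t,x)$ denotes the fields of $M(v)$, then $(L^{-n}\varphi)(v)=(r^{4}L_{\overline U})^{-n}[\varphi(v)]$. This is an analytic function of $(t,x)$ with values in $X$. Thus (\ref{lin}) is a formal series of the kind considered in Lemma \ref{L4}, and by uniqueness it is the required derivative. Evaluation at $t=0$ and $x=0$ gives
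\begin{equation}
\frac{d}{d\lambda}\Big|_{\lambda=0}\operatorname{tr}(\Sigma P_{n})=(-1)^{n}\,T\prod_{j=1}^{n-1}(3j-1)\;(\varphi,L^{-n}\varphi)_{M}.\label{exact}
\end{equation}
By Proposition \ref{P1} and Jensen's inequality for the spectral measure of $\varphi$,
\[
(\varphi,L^{-n}\varphi)_{M}\geq\|\varphi\|_{M}^{2}\left(\frac{\|\varphi\|_{M}^{2}}{(\varphi,L\varphi)_{M}}\right)^{n}.
\]
So the modulus of (\ref{exact}) is at least $c^{n}n!$.

\textbf{II. Almost every parameter.} We use two facts from pluripotential theory \cite{BT,Kl}. First, let $u_{n}$ be plurisubharmonic and locally uniformly bounded above on a connected open set $\mathcal{O}\subset\C^{d}$. Then either $u_{n}\to-\infty$ locally uniformly, or the set where $u_{n}\to-\infty$ is pluripolar. Second, a pluripolar set meets $\R^{d}$ in a set of Lebesgue measure zero.

Take $u_{n}=n^{-1}\log(|P_{n}|/n!)$. In case (i), $P_{n}$ is a polynomial in $A\in\mathcal{O}=\C^{9}$, and Theorem \ref{T1} gives the upper bound. If $u_{n}\to-\infty$ locally uniformly, Cauchy's estimate at $A=\mathrm{Id}$ contradicts (\ref{exact}). Hence $\limsup u_{n}>-\infty$ for almost every real $A$.

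In case (ii), consider the convex set of real $(n_{1},\dots,n_{s},A)$ for which the monatomic densities are positive and the polyatomic densities are either all positive or all zero. By Proposition \ref{P2} and Section \ref{S5}, it has a connected complex neighborhood $\mathcal{O}$ on which the $P_{n}$ are holomorphic and the $u_{n}$ are locally uniformly bounded above. Where the polyatomic densities vanish, $P_{n}$ is the coefficient of the monatomic mixture, by Lemma \ref{L4}. So (\ref{exact}) again excludes the first alternative.
\end{proof}

\begin{remark}
Regarded as a series in $\eps$, the solution of (\ref{formal}) is the Hilbert expansion with initial fields $W$. Hence that expansion diverges for the same data.
\end{remark}

\section{Relaxation to local equilibrium\label{S7}}

We show here that a bounded solution with nearly constant fields is close to $M$ in the norm of $Y$. Only in this section do we have to handle large values of $F-M$. For $0\leq F\leq G$ put
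\[
\phi=\sqrt F-\sqrt M,\qquad d=\int\phi^{2}dZ.
\]
For monatomic species $\log I$ is to be read as zero. Since $\phi^{2}\leq G$ and $k\geq16$, H\"older's inequality gives
\begin{equation}
\int\Zb\left(\Zb^{2}+|\log I|\right)\phi^{2}\,dZ\leq Cd^{4/5}.\label{hol}
\end{equation}

\begin{lemma}\label{L6}
If $0\leq F\leq G$ has the fields $U$, then $d\leq C\left(D(F)+|U-U_{0}|^{2}\right)$.
\end{lemma}

\begin{proof}
Write $\sqrt{F/M}=1+f$. From $(a-b)\log(a/b)\geq4(\sqrt a-\sqrt b)^{2}$ we obtain
\[
\sqrt{D(F)}\geq\|f'+f'_{*}-f-f_{*}\|_{L^{2}(\mathsf{A})}-2\|ff_{*}\|_{L^{2}(\mathsf{A})}.
\]
Since $B\leq C(\nu+\nu_{*})$, the last norm is at most $Cd^{1/2}\|\nu^{1/2}\phi\|_{L^{2}}$. Moreover, $2(\psi,Mf)=U-U_{0}-(\psi,\phi^{2})$. By (\ref{gap}) and (\ref{hol}),
\[
\|\nu^{1/2}\phi\|_{L^{2}}\leq C\left(\sqrt{D(F)}+|U-U_{0}|+d^{4/5}+d^{1/2}\|\nu^{1/2}\phi\|_{L^{2}}\right).
\]
This proves the lemma for small $d$.

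As $d$ is bounded, it remains to show that $D(F_{i})\to0$ and $U_{i}\to U_{0}\in\mathcal{K}$ imply $F_{i}\to M$ in $L^{1}$. Pass to a subsequence for which $F_{i}/G$ converges weak-$*$ in $L^{\infty}$. Fix a species $\alpha$, and let $Q_{i}^{+}$ and $\nu_{i}$ be the gain term and collision frequency of $F_{i}$ for collisions within this species. By the Cauchy--Schwarz inequality, on this species
\[
\|Q_{i}^{+}-\nu_{i}F_{i}\|_{L^{1}}\leq C\sqrt{D(F_{i})}\to0.
\]
The $\nu_{i}$ converge pointwise to a positive limit, because $n_{\alpha}>0$. If $\alpha$ is monatomic, the $Q_{i}^{+}$ are bounded in $H^{1}_{\mathrm{loc}}$. This follows from the estimate $\|Q^{+}(f,f)\|_{\dot H^{1}}\leq C\|(1+|\xi|)^{2}f\|_{L^{2}}^{2}$ for hard spheres \cite{Li,BD}. If $\alpha$ is polyatomic, the outgoing state has a density for almost every incoming pair. Then $Q_{i}^{+}(Z)$ is the integral of $F_{i}\otimes F_{i}$ against a fixed kernel, and it converges wherever $Q^{+}(G,G)$ is finite.

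In both cases a subsequence of $F_{i}$ converges almost everywhere, and hence in $L^{1}$. By Fatou's lemma the limit has zero entropy production, so it equals $M$.
\end{proof}

\begin{proposition}\label{P3}
For every $\eta>0$ there are $a_{\eta},R_{\eta}>0$ with the following property. Let $R>0$, and let $F$ be a bounded solution in $\Omega_{R+R_{\eta}}$ with $|U-U_{0}|\leq a_{\eta}$ there. Then $\|F-M\|_{Y(\Omega_{R})}\leq\eta$.
\end{proposition}

\begin{proof}
Put $h=F-M$, and let $|U-U_{0}|\leq a$.

\textbf{I. Integral smallness.} We have the entropy identity
\[
\nabla_{z}\cdot\mathcal{H}=-D(F),\qquad\mathcal{H}=\int\hx\left(F\log\frac FM-F+M\right)dZ.
\]
To justify it, multiply (\ref{BE}) by $\log((F+\tau)/M)$ and a nonnegative test function, and let $\tau\downarrow0$. Monotone convergence applies to the negative part of $Q^{+}(F,F)\log(F+\tau)$. Dominated convergence applies to all other terms, since $F\leq G$ and $Q^{+}(G,G)|\log M|$ is integrable. In particular $Q^{+}(F,F)\log F$ is locally integrable, and the usual symmetrization is allowed.

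The inequality $f\log f-f+1\leq C(\sqrt f-1)^{2}(1+\log_{+}f)$ and (\ref{hol}) give $|\mathcal{H}|\leq Cd^{4/5}$. Let $0\leq\theta\leq1$ be supported in a cube $z+\Omega_{r}$ inside the domain, with $\theta=1$ on $z+\Omega_{r/2}$ and $|\nabla\theta|\leq C/r$. By Lemma \ref{L6} and Young's inequality,
\[
\int\theta^{5}d\leq\frac Cr\int\theta^{4}d^{4/5}+Ca^{2}r^{4}\leq\frac12\int\theta^{5}d+\frac Cr+Ca^{2}r^{4}.
\]
Since $\|h\|_{L^{1}}^{2}\leq Cd$, it follows that
\begin{equation}
\int_{z+\Omega_{r/2}}\|h(z')\|_{L^{1}}^{2}\,dz'\leq C\left(r^{-1}+a^{2}r^{4}\right).\label{small}
\end{equation}

\textbf{II. Pointwise smallness.} We have $(\T+\nu)h=Q^{+}(F+M,h)-\nu_{h}F$. By Lemma \ref{L1}, the right-hand side is bounded in modulus by $\int\mathsf{k}(Z,Z_{*})|h_{*}|\,dZ_{*}$, where
\[
\mathsf{k}(\cdot,Z_{*})=2Q^{+}(G,\delta_{Z_{*}})+B(\cdot,Z_{*})G.
\]
Since $\Zb G\in X$, the function $\int\mathsf{k}\,G_{*}\,dZ_{*}$ belongs to $X$. For $\lambda\geq1$ and $w\leq\lambda$, integrate along the characteristic over a time $\lambda$, and split $\mathsf{k}$ at the level $\lambda$. At distance at least $C\lambda^{2}$ from the boundary this gives
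\begin{equation}
|h(z,Z)|\leq G_{\lambda}(Z)+\lambda\mathbf{1}_{w\leq\lambda}\int_{0}^{\lambda}\|h(z-\sigma\hx)\|_{L^{1}}\,d\sigma,\label{env}
\end{equation}
where
\[
G_{\lambda}=\left(\mathbf{1}_{w>\lambda}+e^{-c\lambda}\right)G+C\int\mathbf{1}_{\mathsf{k}>\lambda}\,\mathsf{k}\,G_{*}\,dZ_{*}.
\]
By dominated convergence, $\|G_{\lambda}\|\to0$ as $\lambda\to\infty$.

Integrate (\ref{env}) in $Z$. For $\sigma\geq\tau$ use the change of variables $(\sigma,\xi)\mapsto z-\sigma\hx$, whose Jacobian is $\sigma^{3}$. We obtain
\[
\|h(z)\|_{L^{1}}\leq\|G_{\lambda}\|+C_{\lambda}\tau+C_{\lambda}\tau^{-3}\int_{z+\Omega_{C\lambda^{2}}}\|h(z')\|_{L^{1}}\,dz'.
\]
Choose in turn $\lambda$ large, $\tau$ small, $r$ large, and $a$ small. By (\ref{small}), $\|h(z)\|_{L^{1}}$ is then smaller than any prescribed $\eta'>0$, at all points whose distance from the boundary exceeds a constant depending on $\eta'$.

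Finally, use (\ref{env}) again, now with a value of $\lambda$ such that $\|G_{\lambda}\|\leq\eta/2$. It gives $\|h\|_{Y(\Omega_{R})}\leq\eta/2+C_{\lambda}\eta'$, and we choose $\eta'$ accordingly.
\end{proof}

\section{Exponential accuracy\label{S8}}

It remains to prove Theorems \ref{T3} and \ref{T4}. Both proofs reconstruct the solution from a mollification of its fields.

By Lemma \ref{L3} and the contraction principle, there is $c_{1}>0$ with the following property. If $V:\R^{4}\to\C^{s+4}$ is uniformly continuous and $\sup|V|<c_{1}\Lambda_{\rho}^{-2}$, then the equation
\begin{equation}
\A_{\rho}\widetilde h=\E V+Q(\widetilde h,\widetilde h)\label{aux}
\end{equation}
has a unique small solution $\widetilde h=\widetilde h_{\rho}[V]\in Y$, with $\|\widetilde h\|_{Y}\leq C\Lambda_{\rho}\sup|V|$. The map $V\mapsto\widetilde h_{\rho}[V]$ is holomorphic and Lipschitz, and it commutes with translations. Hence $\widetilde h_{\rho}[V]$ is a continuous function of $z$ with values in $X$, and its value at $z=0$ is holomorphic in $V$.

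For $R\geq1$, fix a smooth cutoff $0\leq\theta_{R}\leq1$, supported in $\Omega_{R}$ and equal to one on $\Omega_{R/2}$, with $|\nabla\theta_{R}|\leq C$.

\begin{lemma}\label{L7}
If $c_{1}$ is small enough, the following holds. Let $F=M+h$ be a bounded solution in $\Omega_{R}$ with $\|h\|_{Y(\Omega_{R})}\leq c_{1}\Lambda_{\rho}^{-1}$. Let $V$ be as above, and assume that
\[
\left|V-\rho^{2}j_{\rho}*\left(\theta_{R}(U-U_{0})\right)\right|\leq\eta\quad\text{in }\R^{4}.
\]
Then
\[
\|h-\widetilde h_{\rho}[V]\|_{Y(\Omega_{R/4})}\leq C\Lambda_{\rho}\left(\eta+e^{-c_{0}\rho^{2}R/4}\right).
\]
\end{lemma}

\begin{proof}
Write $\theta=\theta_{R}$. Then
\[
\A_{\rho}(\theta h)=\E\,\rho^{2}j_{\rho}*\left(\theta(U-U_{0})\right)+Q(\theta h,\theta h)+g,
\]
where $g=(\T\theta)h+(\theta-\theta^{2})Q(h,h)$ vanishes on $\Omega_{R/2}$ and satisfies $\|g\|_{Y_{-}}\leq C$. Subtract (\ref{aux}), and apply (\ref{inv}) to $e=\theta h-\widetilde h$ with the weight $\varpi=\exp(-c_{0}\rho^{2}\operatorname{dist}(z,\Omega_{R/4}))$. This gives
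\[
\|\varpi e\|_{Y}\leq C\Lambda_{\rho}\left(\eta+e^{-c_{0}\rho^{2}R/4}+\|\theta h+\widetilde h\|_{Y}\|\varpi e\|_{Y}\right).
\]
Since $\Lambda_{\rho}\|\theta h+\widetilde h\|_{Y}\leq Cc_{1}$, the last term can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $h=F-M$. If $a_{0}$ is small and $\ell_{0}$ is large, Proposition \ref{P3} gives $\|h\|_{Y(\Omega_{\ell/2})}\leq c_{1}\Lambda_{1}^{-1}$. For $\zeta\in\D_{\ell/4}$ define
\[
V_{\zeta}=j_{1}*\left(\theta_{\ell/4}\,(\widetilde U(\cdot+\zeta)-U_{0})\right),\qquad H(\zeta)=\widetilde h_{1}[V_{\zeta}](0).
\]
Then $H$ is holomorphic, and $\|H\|\leq Ca_{0}$. For real $\zeta$, apply Lemma \ref{L7} to $h(\cdot+\zeta)$, with $\rho=1$, $R=\ell/4$, and $\eta=e^{-\ell}$. At every Lebesgue point $\zeta\in\Omega_{\ell/4}$ of $h$ we obtain
\begin{equation}
\|h(\zeta)-H(\zeta)\|\leq\eta_{1}:=Ce^{-c\ell}.\label{close}
\end{equation}

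The residual $g=\T H+LH-Q(H,H)$ is holomorphic with values in $X_{-}$. By Cauchy's estimates, it is bounded and Lipschitz on $\D_{\ell/5+1}$, uniformly in $\ell$. On the real cube,
\[
g=\T(H-h)+L(H-h)-Q(H+h,H-h)
\]
in the sense of distributions. Convolve this identity with a mollifier of width $\sqrt{\eta_{1}}$. By (\ref{close}) the right-hand side becomes $O(\sqrt{\eta_{1}})$, while the left-hand side changes by $O(\sqrt{\eta_{1}})$. Thus $\|g\|_{-}\leq C\sqrt{\eta_{1}}$ in $\Omega_{\ell/5}$. By (\ref{ana}) and (\ref{close}), the function $U_{0}+(\psi,H)-\widetilde U$ is also exponentially small there. With a new $c>0$, inequality (\ref{two}) yields
\[
\|g\|_{-}+|U_{0}+(\psi,H)-\widetilde U|\leq Ce^{-c\ell}\quad\text{in }\D_{\ell/10}.
\]
Now apply Lemma \ref{L5} around a point $(t,x)\in\Omega_{\ell/20}$, with $r=\ell/20$ and $W=\widetilde U(t,x+\cdot)$. For $b=1/(640C_{1})$ we have $\eps_{N}=2b\ell/N\geq2$. Together with (\ref{close}), the lemma gives (\ref{main}). The statement remains true for any smaller $b$.
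\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Put $h=F-M$ and $R=C_{0}\ell^{3}$, with $C_{0}=64/c_{0}$. For large $\ell$, Proposition \ref{P3} gives $\|h\|_{Y(\Omega_{R/2})}\leq c_{1}\Lambda_{1}^{-1}$. Lemma \ref{L7}, with $\rho=1$, $V=0$, and $\eta=\ell^{-7}$, improves this to
\[
\|h\|_{Y(\Omega_{R/8})}\leq C\ell^{-7}.
\]

Now take $\rho=1/\ell$, so that $\Lambda_{\rho}=C\ell^{4}\sqrt{\log(2\ell)}$. For large $\ell$, the last bound is less than $c_{1}\Lambda_{\rho}^{-1}$. The function
\[
V=\rho^{2}j_{\rho}*\left(\theta_{R/8}(U-U_{0})\right)
\]
is entire. Since $\|j_{\rho}(\cdot+\zeta)\|_{L^{1}}\leq C$ for $\zeta\in\D_{\ell}$, we have, for large $\ell$,
\[
\sup_{\R^{4}}|V(\cdot+\zeta)|\leq C\ell^{-9}<c_{1}\Lambda_{\rho}^{-2}\quad\text{for }\zeta\in\D_{\ell}.
\]
Therefore
\[
\widetilde U(\zeta)=U_{0}+\left(\psi,\widetilde h_{\rho}[V(\cdot+\zeta)](0)\right)
\]
is holomorphic in $\D_{\ell}$, and $|\widetilde U-U_{0}|\leq C\Lambda_{\rho}\ell^{-9}\leq a_{0}$. For real $\zeta$, translation invariance gives $\widetilde h_{\rho}[V(\cdot+\zeta)](0)=\widetilde h_{\rho}[V](\zeta)$. Lemma \ref{L7}, applied in $\Omega_{R/8}$ with $\eta=0$, finally shows that
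\[
|U-\widetilde U|\leq C\Lambda_{\rho}e^{-c_{0}\rho^{2}R/32}=C\Lambda_{\rho}e^{-2\ell}\leq e^{-\ell}\quad\text{in }\Omega_{\ell},
\]
which is (\ref{ana}).
\end{proof}

\end{document}
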